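\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\Ef}{\mathfrak E}
\newcommand{\Gf}{\mathfrak G}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Nc}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
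\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}:}

\title{Asymptotic equivalence for nonparametric regression with dependent errors: non-Gaussian processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nonparametric regression with errors that are both dependent and non-Gaussian, and we prove global asymptotic equivalence with the Gaussian white noise model. The noise level is determined by the Fisher information rate of the error process, and in general not by its long-run variance. For Markov errors with a regular transition density and mixing coefficients of order $k^{-\gamma}$, $0<\gamma\le1$, equivalence holds over H\"older classes of any smoothness $\beta>1/(2\gamma)$. This bound is exact: we construct such a chain for which, if $\beta\le 1/(2\gamma)$, the regression model is not asymptotically equivalent to any linear model with Gaussian noise. For nonlinear autoregressive, ARCH, GARCH and hidden Markov errors we obtain the optimal range $\beta>1/2$. The results rest on a non-asymptotic bound for the Le Cam distance between a location model with arbitrary dependence and a Gaussian shift. The underlying randomization is explicit. It is a Hamiltonian flow that moves the signal from the given noise into Gaussian noise.
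\end{abstract}

\section{Introduction}

Brown and Low \cite{BL96} proved that the regression model
\begin{equation}\label{eq:regr}
Y_{i,n}=f\Big(\frac in\Big)+\eps_i,\qquad i=1,\dots,n,
\end{equation}
with independent $\Nc(0,1/J)$ errors is asymptotically equivalent to the Gaussian white noise model
\begin{equation}\label{eq:GWN}
\dd Y_t=f(t)\,\dd t+\frac1{\sqrt{nJ}}\,\dd W_t,\qquad t\in[0,1],
\end{equation}
if $f$ ranges over a H\"older class of smoothness $\beta>1/2$. Every decision problem with bounded loss then has asymptotically the same attainable risks in both models. The bound $1/2$ cannot be lowered \cite{BL96,BZ98}. Other designs are treated, among others, by Rei\ss\ \cite{Rei08} and by Jirak, Meister and Rohde \cite{JMR26}.

The two assumptions on the errors, normality and independence, have been relaxed one at a time. Grama and Nussbaum \cite{GN98,GN02} keep independence. They show that the equivalence persists for a regular error density with Fisher information $J$. Normality is kept by Carter \cite{Car09}, who works with noise that is decorrelated by a wavelet transform, by Schmidt-Hieber \cite{SH14}, who studies fractional Gaussian noise, and by Dette and Kroll \cite{DK21}, who study increments of Gauss-Markov processes. The equivalence theorem of Golubev, Nussbaum and Zhou \cite{GNZ10} for spectral density estimation also concerns Gaussian data. Grama and Neumann \cite{GN06} point out that dependent non-Gaussian observations in discrete time are much harder. For nonparametric autoregression with independent innovations they obtain a local equivalence when $\beta>5/2$. We know of no published equivalence theorem for \eqref{eq:regr} with errors from a nonlinear time series, even an ARCH(1) process.

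In this paper both assumptions are dropped. We prove that \eqref{eq:regr} and \eqref{eq:GWN} are globally asymptotically equivalent for a large class of error processes, where $J$ is now the Fisher information per observation for a common shift of all errors. The errors need not be linear or Markov, and they need not have any moments. As in \cite{BL96,GN02,SH14,DK21}, their law is known. For regular Markov errors with strong mixing coefficients $O(k^{-\gamma})$, $0<\gamma\le 1$, the condition for equivalence is
\begin{equation}\label{eq:threshold}
2\beta\gamma>1 .
\end{equation}
Thus mixing at the rate $1/k$ already gives the full range $\beta>1/2$ of the independent Gaussian case, and any slower polynomial rate can be compensated by smoothness. We also show that \eqref{eq:threshold} cannot be weakened for any $\gamma$, not even to $2\beta\gamma\ge1$.

The existing proofs depend on the assumption that they retain. In \cite{SH14,DK21} the problem is reduced to approximation in the reproducing kernel Hilbert space of a Gaussian process. In \cite{GN02} the experiment is localized and factorized into independent blocks, and the likelihoods are coupled by a Hungarian construction. Our proof of equivalence uses no such coupling and no central limit theorem. We place an independent Gaussian vector next to the data and let the pair evolve under a differential equation that does not involve $f$. After a quarter of a period the signal has left the data and sits in the Gaussian vector. Since the flow is invertible, it bounds both deficiencies. All that it requires from the errors is the existence of asymptotically linear efficient estimators.

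Several ingredients have a history in other contexts. Rotating one random vector into another is a standard device of Gaussian analysis \cite{Pis86}. Hamiltonian dynamics with an auxiliary Gaussian momentum underlie the hybrid Monte Carlo method \cite{DKPR87}. Randomizations that proceed one resolution level at a time appear in \cite{BCLZ04,Rei08}, and the improvement of a preliminary estimator by Newton steps is classical \cite{LY00}. Local asymptotic normality for parametric trends in autoregressive models goes back to Swensen \cite{Swe85}.

Section~\ref{s:score} introduces the class of error processes and gives examples. Section~\ref{s:abstract} contains the general bound for the Le Cam distance. In Section~\ref{s:main} we state the equivalence theorem for H\"older classes and the counterexample. The proofs are collected in the Appendix.

\subsection*{Notation}
For vectors, $|\cdot|$ is the Euclidean norm, and $|\cdot|_1$, $|\cdot|_\infty$ are the sum and maximum norms. For random variables, $\|\cdot\|_p$ is the $L^p$ norm. The cardinality of a set $I$ is $|I|$. We write $\TV(\cdot,\cdot)\in[0,1]$ for the total variation distance between two laws, or between the laws of two random elements. The relation $a_n\lesssim b_n$ means $a_n=O(b_n)$, and $a_n\asymp b_n$ means that also $b_n=O(a_n)$. Finally, $a_n\lessapprox b_n$ means that $a_n=O(n^\eta b_n)$ for every $\eta>0$. Implied constants never depend on $f$.

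\section{The score of a dependent error process}\label{s:score}

For Gaussian errors all relevant information is contained in the covariance kernel. In our setting this role is taken by the score. Section~\ref{subs:score} states the assumption on it, and Section~\ref{subs:examples} shows that the assumption holds for the usual time series models.

\subsection{Scores and Fisher information}\label{subs:score}

Let $\eps$ be a random vector in $\R^n$. An integrable random vector $S$ on the same probability space is a \emph{score} of $\eps$ if
\begin{equation}\label{eq:stein}
\Eb[S\,F(\eps)]=\Eb[\nabla F(\eps)]\qquad\text{for all }F\in C_c^1(\R^n).
\end{equation}
If $\eps$ has a smooth density $e^{-H}$ and $\nabla H(\eps)$ is integrable, then $\nabla H(\eps)$ is a score. One may also use a joint or conditional density that involves further variables, since $S$ need not be a function of $\eps$. Multiplying $F$ by a smooth cutoff extends \eqref{eq:stein} to all $F\in C^1$ for which $F(\eps)$, $SF(\eps)$ and $\nabla F(\eps)$ are integrable. Applying \eqref{eq:stein} to $F(\cdot+tv)$ and integrating over $t\in[0,1]$ gives
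\begin{equation}\label{eq:shift}
\TV(v+\eps,\eps)\le\tfrac12\,\Eb|\ip vS|,\qquad v\in\R^n .
\end{equation}

Now let $(\eps_i)_{i\ge1}$ be the error process, and write $\eps=(\eps_1,\dots,\eps_n)$. The following assumption has two parameters, $J>0$ and $\gamma\in(0,1]$.

\begin{assumption}\label{ass}
For every $n$ there are a score $S$ of $\eps$ and a $C^2$ map $\Psi\colon\R^n\to\R^n$ with the following properties. The constants do not depend on $n$ or on the interval $I\subset\{1,\dots,n\}$.
\begin{enumerate}[(a)]
\item\label{a} For every $p\ge 1$ we have $\Eb M^p=O(n)$, where
\begin{align*}
M=1+|S-\Psi(\eps)|_1+\max_i\Big\{&|\Psi_i(\eps)|+\sum_k(1+|i-k|)\,|\partial_k\Psi_i(\eps)|\\
&+\sup_{|u|_\infty\le1}\sum_{k,l}|\partial_k\partial_l\Psi_i(\eps+u)|\Big\}.
\end{align*}
\item\label{b} The functions $\kappa_i=\sum_k\partial_k\Psi_i$ satisfy
\[
\Eb\Big|\sum_{i\in I}(\kappa_i(\eps)-J)\Big|^2\le C|I|^{2-\gamma}.
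\]
\item\label{c} There is a characteristic function $\varphi$ such that, for every $\omega\in\R$,
\[
\Eb\Big|\sum_{i\in I}(e^{\ii\omega\eps_i}-\varphi(\omega))\Big|^2\le C_\omega|I|^{2-\gamma}.
\]
\end{enumerate}
\end{assumption}

Condition \ref{a} says that, apart from boundary effects, $S_i$ is a smooth function of the errors that depends mainly on those near $i$. The variable $\kappa_i(\eps)$ is the observed information at time $i$. Conditions \ref{b} and \ref{c} are mean square ergodic theorems with a rate, and for stationary sequences they only concern autocovariances. By \ref{b} and Lemma~\ref{lem:moments} below,
\begin{equation}\label{eq:J}
J=\lim_{n\to\infty}\frac1n\,\Eb\Big(\sum_{i=1}^nS_i\Big)^2 ,
\end{equation}
and we call $J$ the \emph{Fisher information rate}.

\subsection{Markov chains and other examples}\label{subs:examples}

Let $(\eps_i)_{i\in\Z}$ be a stationary Markov chain of order $r\ge1$. We call it \emph{regular} if it has a transition density $\exp(-h(x_{-r},\dots,x_0))$ with $h\in C^3(\R^{r+1})$, and if for each partial derivative $\tilde h$ of $h$ of order one, two or three the variable
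\[
\sup_{|u|_\infty\le1}\big|\tilde h\big((\eps_{-r},\dots,\eps_0)+u\big)\big|
\]
has moments of all orders. We write $\partial$ for the sum of the $r+1$ partial derivatives and $\alpha(k)$ for the strong mixing coefficients of the chain.

\begin{proposition}\label{prop:markov}
A regular Markov chain with $\alpha(k)=O(k^{-\gamma})$, $0<\gamma\le1$, satisfies Assumption~\ref{ass} with every exponent $\gamma'\in(0,\gamma)$ and with
\begin{equation}\label{eq:Jmarkov}
J=\Eb\big[(\partial h)^2(\eps_{-r},\dots,\eps_0)\big]\in(0,\infty).
\end{equation}
\end{proposition}

As an example, consider the nonlinear autoregression with ARCH innovations
\begin{equation}\label{eq:arch}
\eps_i=\mu(\eps_{i-1})+\sigma(\eps_{i-1})Z_i,\qquad Z_i\text{ i.i.d. }\Nc(0,1).
\end{equation}
Suppose that $\mu,\sigma\in C^3$ have bounded derivatives of orders one to three, that $\inf\sigma>0$, and that $\limsup_{|x|\to\infty}(|\mu(x)|+\sigma(x))/|x|<1$. Compact sets are small and $1+|x|$ is a geometric drift function. Hence there is a stationary solution, and it is geometrically mixing \cite[Chapters 15 and 16]{MT09}. The derivatives of $h(x,y)$ are quadratic polynomials in $z=(y-\mu(x))/\sigma(x)$ with bounded coefficients, and $|z|\lesssim1+|Z_0|$ within distance one of $(\eps_{-1},\eps_0)$. So the chain is regular, and \eqref{eq:Jmarkov} becomes
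\begin{equation}\label{eq:Jarch}
J=\Eb\bigg[\frac{(1-\mu'(\eps_0))^2+2\sigma'(\eps_0)^2}{\sigma(\eps_0)^2}\bigg].
\end{equation}

The next two processes are in general not Markov of any order.

\begin{proposition}\label{prop:other}
Assumption~\ref{ass} holds with $\gamma=1$ and some $J>0$ in the following cases.
\begin{enumerate}[(i)]
\item \emph{Hidden Markov errors.} $(X_i)$ is a stationary Markov chain on a finite set with positive transition probabilities. Given this chain, the $\eps_i$ are independent with densities $\exp(-g_{X_i})$. These densities have moments of all orders, and the first three derivatives of each $g_x\in C^3$ grow at most polynomially.
\item \emph{GARCH errors.} $\eps_i=\sqrt{v_i}\,Z_i$ and $v_{i+1}=a_0+a_1\eps_i^2+bv_i$, where $a_0,a_1,b>0$, $a_1+b<1$, and the $Z_i$ are i.i.d.\ $\Nc(0,1)$. The initial variance $v_1\ge a_0$ is bounded and independent of $(Z_i)_{i\ge1}$. Here $J$ does not depend on the law of $v_1$.
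\end{enumerate}
\end{proposition}

Both propositions are proved in Appendix~\ref{app:examples}.

\section{An abstract criterion for asymptotic equivalence}\label{s:abstract}

After fixing the terminology, we state a bound that compares an arbitrary location model on $\R^n$ with a Gaussian one. Assumption~\ref{ass} is not used in this section.

\subsection{Comparison of experiments}

Let $\Ef=(\Pb_\theta)_{\theta\in\Theta}$ and $\Gf=(\Qb_\theta)_{\theta\in\Theta}$ be experiments with Polish sample spaces. The deficiency and the Le Cam distance are
\[
\delta(\Ef,\Gf)=\inf_K\sup_{\theta\in\Theta}\TV(K\Pb_\theta,\Qb_\theta),\qquad
\Delta(\Ef,\Gf)=\max\{\delta(\Ef,\Gf),\delta(\Gf,\Ef)\},
\]
where $K$ runs through the Markov kernels between the sample spaces; see \cite{LY00}. Two sequences of experiments are asymptotically equivalent, written $\Ef_n\approx\Gf_n$, if $\Delta(\Ef_n,\Gf_n)\to0$.

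\subsection{From efficient estimators to equivalence}

Let $\eps$ be a random vector in $\R^n$ with score $S$, let $J>0$, and let $\xi\sim\Nc(0,J^{-1}\mathrm{Id})$ be independent of $(\eps,S)$. Let $U_0,\dots,U_N$ be mutually orthogonal subspaces of $\R^n$ with orthogonal projections $Q_0,\dots,Q_N$, and let $\Theta$ be a bounded subset of their sum. Put
\[
\Theta_j=\Big\{\lambda Q_j\theta+\sum_{k>j}Q_k\theta:\ \theta\in\Theta,\ 0\le\lambda\le1\Big\}
\]
and
\begin{equation}\label{eq:rj}
\begin{split}
r_j=\inf_{T,\chi}\Big\{&\sqrt J\sup_{\vartheta\in\Theta_j}\Eb\Big[\chi(\eps)\,\big|T(\vartheta+\eps)-Q_j\vartheta-J^{-1}Q_jS\big|\Big]\\
&+\Eb[1-\chi(\eps)]+J^{-1/2}\,\Eb|Q_j\nabla\chi(\eps)|\Big\}.
\end{split}
\end{equation}
The infimum is over all continuous $T\colon\R^n\to U_j$ and all $C^1$ functions $\chi\colon\R^n\to[0,1]$. For $\chi\equiv1$ the expression is the remainder in the usual linear expansion of an efficient estimator $T$ of $Q_j\vartheta$. The weight $\chi$ allows us to discard a small set of errors on which the estimator fails.

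\begin{theorem}\label{thm:abstract}
For every $r>r_0+\dots+r_N$ there is a diffeomorphism $\Phi$ of $\R^n\times\R^n$ such that
\begin{equation}\label{eq:swap}
\sup_{\theta\in\Theta}\TV\big(\Phi(\theta+\eps,\,\xi),\ (\eps,\,\theta+\xi)\big)\le r .
\end{equation}
In particular, the experiments with observations $\theta+\eps$ and $\theta+\xi$, $\theta\in\Theta$, have Le Cam distance at most $r_0+\dots+r_N$.
\end{theorem}

The proof is given in Appendix~\ref{app:abstract}. The map $\Phi$ is obtained by solving
\begin{equation}\label{eq:ode}
\dot y=-Q_jz,\qquad \dot z=T_j(y)
\end{equation}
for time $\pi/2$, successively for $j=0,\dots,N$, where $T_j$ is a smooth near-minimizer in \eqref{eq:rj}. If $\eps$ has the law of $\xi$, one can take $T_j=Q_j$, and \eqref{eq:ode} is a rotation. In general the signal still rotates, while the two noise vectors approximately follow Hamilton's equations, which preserve their joint law. The order of the levels matters. When level $j$ is treated, the coarser components of the signal have already been removed from $y$, so they do not disturb the estimation of the finer ones.

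\section{H\"older classes and a counterexample}\label{s:main}

We now apply Theorem~\ref{thm:abstract} to the regression model, and then show that the resulting smoothness condition is sharp.

\subsection{Equivalence with white noise over H\"older classes}

For $\beta,L>0$ let $\ell=\lceil\beta\rceil-1$, and let $\Fc(\beta,L)$ consist of all $f\in C^\ell[0,1]$ with
\[
\max_{0\le k\le\ell}\,\sup_t|f^{(k)}(t)|\le L,\qquad |f^{(\ell)}(s)-f^{(\ell)}(t)|\le L|s-t|^{\beta-\ell}.
\]
We denote by $\Ef_{1,n}$ and $\Ef_{2,n}$ the experiments \eqref{eq:regr} and \eqref{eq:GWN} with parameter set $\Fc(\beta,L)$.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold with parameters $J$ and $\gamma$, and let $\beta>1/(2\gamma)$. Then $\Ef_{1,n}\approx\Ef_{2,n}$. More precisely,
\[
\Delta(\Ef_{1,n},\Ef_{2,n})\lessapprox n^{-\frac{2\beta\gamma-1}{4\beta+2}} .
\]
\end{theorem}

The proof is in Appendix~\ref{app:main}. Together with Section~\ref{subs:examples} the theorem gives the following.

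\begin{corollary}\label{cor}
If the errors form a regular Markov chain with $\alpha(k)=O(k^{-\gamma})$, $0<\gamma\le1$, then $\Ef_{1,n}\approx\Ef_{2,n}$ for all $\beta>1/(2\gamma)$, with $J$ as in \eqref{eq:Jmarkov}. For the errors \eqref{eq:arch} and those of Proposition~\ref{prop:other}, the equivalence holds for all $\beta>1/2$.
\end{corollary}

The equivalence extends to the stationary GARCH process, whose initial variance is unbounded. Indeed, conditioning on $\{v_1\le R\}$ changes the laws of the observations by at most $\Pb(v_1>R)$ in total variation, uniformly in $f$ and $n$, and we can let $R\to\infty$.

\begin{remark}[The noise level]
Suppose that the errors have a long-run variance $\sigma_\infty^2=\lim n^{-1}\operatorname{Var}(\eps_1+\dots+\eps_n)$. The invariance principle for partial sums suggests the model \eqref{eq:GWN} with $1/J$ replaced by $\sigma_\infty^2$. From \eqref{eq:stein} with $F(x)=\sum_i(x_i-\Eb\eps_i)$, the Cauchy-Schwarz inequality and \eqref{eq:J} we get $1/J\le\sigma_\infty^2$. The inequality can be strict even for uncorrelated, conditionally Gaussian errors. For ARCH(1) errors, where $\mu=0$ and $\sigma(x)^2=a_0+a_1x^2$ with $0<a_1<1$, formula \eqref{eq:Jarch} gives $J>1/\Eb\sigma(\eps_0)^2=1/\sigma_\infty^2$. White noise models with different noise levels are not asymptotically equivalent, as one sees by testing $f=0$ against $f=n^{-1/2}$. So in this case the invariance principle points to the wrong experiment.
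\end{remark}

\begin{remark}[Gauss-Markov limits]
Dette and Kroll \cite{DK21} take the errors $\sqrt n(\Xi_{i/n}-\Xi_{(i-1)/n})$, where $\Xi_t=v(t)W_{q(t)}$. They assume that $v$ and $q'$ are positive and that $v'$ and $q'$ are H\"older continuous of order greater than $1/2$. For $\beta>1/2$ they prove equivalence with the observation of $\int_0^tf+n^{-1/2}\Xi_t$, $t\in[0,1]$. This conclusion remains true if, in the discrete model, $\Xi_{i/n}$ is replaced by
\[
v(i/n)\sum_{k\le i}(Jq_k/n)^{1/2}\eps_k,\qquad q_k=n\big(q(k/n)-q((k-1)/n)\big),
\]
where $(\eps_k)$ satisfies Assumption~\ref{ass} for all $\gamma<1$. To see this, form partial sums of the data, divide by $v$ and take increments, as in \cite[Section~4.3]{DK21}. After division by $\sqrt{q_k}$ one observes $\theta_k+\sqrt J\eps_k$ with
\[
\theta_k=q_k^{-1/2}\bigg(\frac{f(k/n)}{v(k/n)}+\Big(\frac1{v(k/n)}-\frac1{v((k-1)/n)}\Big)\sum_{i<k}f(i/n)\bigg).
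\]
These are values of a function in a fixed H\"older ball of order greater than $1/2$. Theorem~\ref{thm:main} applies both to $(\eps_k)$ and to i.i.d.\ $\Nc(0,1/J)$ errors, so the former may be replaced by the latter.
\end{remark}

\begin{remark}
For independent errors, Theorem~\ref{thm:main} gives an explicit randomization for the location model of \cite{GN02}. In that special case the conditions of \cite{GN02} on the error density are weaker than ours. We have not tried to minimize the number of derivatives and moments in Assumption~\ref{ass}\ref{a}.
\end{remark}

\subsection{Non-equivalence for a slowly mixing Markov chain}

For $\beta\le1/2$ the equivalence with \eqref{eq:GWN} fails for every error process, because $\Fc(\beta,L)$ then contains functions of $L^2$ norm $\asymp n^{-1/2}$ that vanish at all design points. For $\gamma<1$ there is a second obstruction, and changing the covariance of the Gaussian model does not remove it. We call an experiment \emph{linear Gaussian} if one observes $\mathcal Af+X$, where $\mathcal A$ is a linear map into a separable Banach space and $X$ is a centered Gaussian element of that space. This includes white noise of any level and the discrete and continuous models of \cite{SH14,DK21}.

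\begin{theorem}\label{thm:counter}
For every $\gamma\in(0,1]$ there is a regular Markov chain of order one with $\alpha(k)=O(k^{-\gamma})$ that has the following property. If $0<\beta\le1/(2\gamma)$ and $L>0$, then
\[
\liminf_{n\to\infty}\Delta(\Ef_{1,n},\Gf_n)>0
\]
for every sequence of linear Gaussian experiments $\Gf_n$ with parameter set $\Fc(\beta,L)$. In particular, for this chain $\Ef_{1,n}\approx\Ef_{2,n}$ holds if and only if $\beta>1/(2\gamma)$.
\end{theorem}

The chain is constructed in Appendix~\ref{app:counter}. Like the classical examples of polynomial mixing \cite{Dav73}, it makes rare long excursions. During an excursion its observations are more informative than usual. The condition $\beta\le1/(2\gamma)$ ensures that, with probability bounded away from zero, some excursion covers a whole window of the critical length $n^{2\beta/(2\beta+1)}$.

\appendix

\section{Proof of Theorem~\ref{thm:abstract}}\label{app:abstract}

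Multiplying $\eps$, $\xi$ and $\Theta$ by $\sqrt J$ and dividing $S$ by $\sqrt J$ leaves the $r_j$ unchanged. So we assume $J=1$. Choose numbers $r_j'>r_j$ with sum $r$.

\step{First step}
Fix $j$ and write $Q=Q_j$. Choose $(T,\chi)$ for which the expression in \eqref{eq:rj} is smaller than $r_j'$. We may assume that $T\in C_c^\infty(\R^n;U_j)$. Indeed, let $\pi_R$ be the metric projection onto the centered ball of radius $R$, and let $V=Q\vartheta+QS$. Then $|\pi_RT-V|\le|T-V|+|\pi_RV-V|$, and the last term tends to zero in mean as $R\to\infty$, uniformly in $\vartheta\in\Theta_j$. The continuous map $\pi_RT$ is a locally uniform limit of smooth compactly supported maps bounded by $R$. Since the laws of $\vartheta+\eps$, $\vartheta\in\Theta_j$, are tight, the claim follows.

The vector field $b(y,z)=(-Qz,T(y))$ is now smooth and Lipschitz. It generates a flow of diffeomorphisms $\Phi^j_t$, which does not depend on $\theta$.

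\step{Second step}
Fix $\theta\in\Theta$ and put $u=Q\theta$. For $0\le t\le\pi/2$ define
\[
\vartheta_t=u\cos t+\sum_{k>j}Q_k\theta\in\Theta_j,\qquad
X^j_t=\Big(\vartheta_t+\eps,\ \sum_{k<j}Q_k\theta+u\sin t+\xi\Big).
\]
We show that
\begin{equation}\label{eq:onelevel}
\TV\big(\Phi^j_{\pi/2}(X^j_0),\,X^j_{\pi/2}\big)\le r_j' .
\end{equation}
Let $G\in C_c^\infty(\R^{2n})$ with $|G|\le1$, and put $G_t=G\circ\Phi^j_{\pi/2-t}$. These functions are smooth, bounded by one and supported in a common compact set, and $\partial_tG_t=-\ip b{\nabla G_t}$. Applying $Q$ to the second component of $X_t^j$ gives $u\sin t+Q\xi$, and $u\cos t=Q\vartheta_t$. Hence
\[
\frac{\dd}{\dd t}\Eb\big[\chi(\eps)G_t(X^j_t)\big]
=\Eb\Big[\chi(\eps)\Big(\ip{Q\xi}{\nabla_yG_t(X^j_t)}+\ip{Q\vartheta_t-T(\vartheta_t+\eps)}{\nabla_zG_t(X^j_t)}\Big)\Big].
\]
In the first term we condition on $\xi$ and apply \eqref{eq:stein} to the product of $\chi$ and $G_t$. In the second we condition on $\eps$ and use Gaussian integration by parts. The derivative becomes
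\[
\Eb\big[G_t(X^j_t)\,\ip\xi{R_t}\big],\qquad
R_t=\chi(\eps)\big(QS+Q\vartheta_t-T(\vartheta_t+\eps)\big)-Q\nabla\chi(\eps).
\]
Since $R_t$ is independent of $\xi$, its absolute value is at most $\sqrt{2/\pi}\,\Eb|R_t|$. We integrate over $t$ and remove the weight $\chi$ at both ends. This gives
\[
\big|\Eb G(X^j_{\pi/2})-\Eb G(\Phi^j_{\pi/2}(X^j_0))\big|\le\sqrt{\pi/2}\,\sup_t\Eb|R_t|+2\,\Eb[1-\chi(\eps)]\le2r_j'.
\]
The supremum of the left-hand side over $G$ is twice the total variation distance, so \eqref{eq:onelevel} holds.

\step{Third step}
We have $X^0_0=(\theta+\eps,\xi)$, $X^j_{\pi/2}=X^{j+1}_0$ and $X^N_{\pi/2}=(\eps,\theta+\xi)$. By \eqref{eq:onelevel} and the triangle inequality, $\Phi=\Phi^N_{\pi/2}\circ\dots\circ\Phi^0_{\pi/2}$ satisfies \eqref{eq:swap}. Given the observation $y=\theta+\eps$, draw $\xi$ and return the second component of $\Phi(y,\xi)$. Given $z=\theta+\xi$, draw $\eps$ and return the first component of $\Phi^{-1}(\eps,z)$. These two kernels show that both deficiencies are at most $r$. \qed

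\section{Proofs for Section~\ref{s:main}}

We begin with a moment bound for the score, which needs no mixing.

\begin{lemma}\label{lem:moments}
Under Assumption~\ref{ass}\ref{a}, for every $p\ge1$ and uniformly in $v\in\R^n$,
\[
\|\ip v{\Psi(\eps)}\|_p+\|\ip vS\|_p\lessapprox(|v|_1|v|_\infty)^{1/2}.
\]
Moreover, $\Eb(\sum_iS_i)^2=\sum_i\Eb\kappa_i(\eps)+o(n)$.
\end{lemma}

\begin{proof}
Condition \ref{a} implies $\|M\|_p\lessapprox1$ for all $p$. Put $X=\ip v{\Psi(\eps)}$ and $\lambda=(|v|_1|v|_\infty)^{1/2}$. Then $|X-\ip vS|\le\lambda M$ and $|\sum_{i,k}v_iv_k\partial_k\Psi_i(\eps)|\le\lambda^2M$. For even $p$, identity \eqref{eq:stein} with $F=\ip v\Psi^{p-1}$ yields
\[
\Eb X^p\le(p-1)\lambda^2\,\Eb[X^{p-2}M]+\lambda\,\Eb[|X|^{p-1}M].
\]
H\"older's inequality gives $\|X\|_p\lesssim\lambda\|M\|_p$, which proves the first claim. For $v=(1,\dots,1)$ we have $\Eb[X\ip vS]=\sum_i\Eb\kappa_i(\eps)$ by \eqref{eq:stein}. This differs from $\Eb\ip vS^2$ by at most $\|M\|_2\|\ip vS\|_2\lessapprox\sqrt n$.
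\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

We choose the subspaces, linearize $\Psi$, and then bound the quantities \eqref{eq:rj}. Throughout, $n$ is large. Put
\[
j_0=\Big\lfloor\frac{\log_2n}{2\beta+1}\Big\rfloor,\quad j_1=2j_0,\quad D=2^{j_0},\quad m_j=n2^{-j},\quad m=m_{j_0},\quad\rho=n^{-\frac{2\beta\gamma-1}{4\beta+2}} .
\]
Then $n=Dm$ and
\begin{equation}\label{eq:scales}
D^{-\beta}\asymp m^{-1/2},\qquad m_{j_1}^{-1/2}=\sqrt{D/m}=\sqrt n/m\le\sqrt{Dm^{-\gamma}}\asymp\rho .
\end{equation}

\step{First step (subspaces)}
For $j_0\le j\le j_1$, the \emph{blocks of level $j$} are the $2^j$ sets $\{i:(k-1)m_j<i\le km_j\}$. These partitions are nested, and all block lengths tend to infinity. Let $V_j\subset\R^n$ be the space of vectors that are polynomials in $i$ of degree at most $\ell$ on each block of level $j$. Let $P_j$ be the orthogonal projection onto $V_j$.

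On a block $I$ we use the coordinate $z_{i,I}=(i-\min I)/|I|\in[0,1)$. The matrix $(|I|^{-1}\sum_{i\in I}z_{i,I}^{r+s})_{0\le r,s\le\ell}$ converges to the Hilbert matrix, which is positive definite. Therefore
\begin{equation}\label{eq:poly}
v_i=\sum_{r\le\ell}c_rz_{i,I}^r\ \text{ on }I\quad\Longrightarrow\quad\sum_r|c_r|\lesssim\Big(\frac1{|I|}\sum_{i\in I}v_i^2\Big)^{1/2}.
\end{equation}
So $V_j$ has an orthonormal basis with $\ell+1$ vectors $e$ per block, each supported on its block and satisfying $|e|_\infty\lesssim m_j^{-1/2}$. It follows that, for $v\in V_j$ and $x\in\R^n$,
\begin{equation}\label{eq:proj}
|v|_\infty\lesssim m_j^{-1/2}|v|,\qquad|P_jx|\lesssim m_j^{-1/2}|x|_1,\qquad|P_jx|_\infty\lesssim|x|_\infty .
\end{equation}
Write $\theta_f=(f(i/n))_{i\le n}$. Taylor's formula and the last bound give
\begin{equation}\label{eq:approx}
|\theta_f-P_j\theta_f|_\infty\lesssim2^{-j\beta}.
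\end{equation}

Put $\theta=P_{j_1}\theta_f$, so that $|\theta_f-\theta|_\infty\lesssim1/m$. By \eqref{eq:shift}, Lemma~\ref{lem:moments} and \eqref{eq:scales},
\[
\TV(\theta_f+\eps,\theta+\eps)\lessapprox\sqrt n/m\lesssim\rho .
\]
The step function with value $\theta_i$ on $((i-1)/n,i/n]$ differs from $f$ by $O(n^{-\min(\beta,1)}+1/m)=O(1/m)$. Using it as the drift in \eqref{eq:GWN} changes the law by $O(\sqrt n/m)$ in total variation. For such drifts the rescaled increments $n(Y_{i/n}-Y_{(i-1)/n})$ are sufficient, and they have the law of $\theta+\xi$.

It remains to compare $\theta+\eps$ and $\theta+\xi$. We apply Theorem~\ref{thm:abstract} with the levels numbered $j_0,\dots,j_1$, with $Q_{j_0}=P_{j_0}$ and $Q_j=P_j-P_{j-1}$ for $j>j_0$, and with $\Theta=\{P_{j_1}\theta_f:f\in\Fc(\beta,L)\}$. There are $O(\log n)$ levels, so it suffices to prove
\begin{equation}\label{eq:goal}
\max_jr_j\lessapprox\rho .
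\end{equation}

\step{Second step (linearization)}
Let $A$ be the random matrix $(\partial_k\Psi_i(\eps))_{i,k}-J\,\mathrm{Id}$. For all $u$ with $|u|_\infty\le1$, condition \ref{a} gives
\begin{equation}\label{eq:taylor}
\begin{gathered}
\Psi(\eps+u)=\Psi(\eps)+Ju+Au+R(u),\\
|Au|_\infty\lesssim M|u|_\infty,\qquad|R(u)|_\infty\le M|u|_\infty^2 .
\end{gathered}
\end{equation}
The matrix $A$ is not small, but averaging over blocks reduces it. For a block $I$ of level $j$ and $0\le r\le2\ell$ put
\[
a_{I,r}(x)=\frac1{|I|}\sum_{i\in I}z_{i,I}^r\,(\kappa_i(x)-J),\qquad
B_j=\Big(\sum_{I,r}a_{I,r}(\eps)^2\Big)^{1/2}+\frac{2^{j/2}M\log n}{m_j},
\]
where the last sum runs over all blocks of level $j$. The weights $z_{i,I}^r\in[0,1]$ are monotone in $i$, and hence are mixtures of indicators of intervals. So \ref{b} and Minkowski's inequality give
\begin{equation}\label{eq:EB}
\|a_{I,r}(\eps)\|_2\lesssim m_j^{-\gamma/2},\qquad\Eb B_j\lessapprox2^{j/2}m_j^{-\gamma/2}.
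\end{equation}
We claim that, with a deterministic constant,
\begin{equation}\label{eq:compress}
|P_jAv|\lesssim m_j^{1/2}B_j|v|_\infty\qquad\text{for all }v\in V_j .
\end{equation}
Let $e$ be a basis vector supported on $I$. Then
\[
\ip e{Av}=\sum_{i\in I}e_iv_i(\kappa_i(\eps)-J)+\sum_{i\in I}e_i\sum_k\partial_k\Psi_i(\eps)(v_k-v_i).
\]
By \eqref{eq:poly}, the first sum is $O(m_j^{1/2}|v|_\infty\sum_r|a_{I,r}(\eps)|)$. Let $d_i$ be the distance from $i\in I$ to $\Z\setminus I$. Then $|v_k-v_i|\lesssim|v|_\infty|k-i|/d_i$. For $k\in I$ this follows from \eqref{eq:poly}, and for $k\notin I$ from $|k-i|\ge d_i$. Since $\sum_{i\in I}1/d_i\lesssim\log n$, the second sum is $O(m_j^{-1/2}|v|_\infty M\log n)$. Summing the squares over $e$ proves \eqref{eq:compress}.

For $k>j_0$ we have $Q_k\theta\in V_k$, and $|Q_k\theta|_\infty\lesssim2^{-k\beta}$ by \eqref{eq:approx}. Put $\Gamma=\sum_{k=j_0+1}^{j_1}|P_kAQ_k\theta|$. Since $\beta>\gamma/2$, we obtain from \eqref{eq:EB} and \eqref{eq:compress}
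\begin{equation}\label{eq:Gamma}
\Eb\Gamma\lessapprox\sqrt n\sum_{k>j_0}m_k^{-\gamma/2}2^{-k\beta}\lesssim\sqrt n\,m^{-\gamma/2}D^{-\beta}\asymp\rho .
\end{equation}

\step{Third step (levels $j>j_0$)}
Take $\chi\equiv1$ and $T=J^{-1}Q_j\Psi$. Every $\vartheta=\lambda Q_j\theta+\sum_{k>j}Q_k\theta$ in $\Theta_j$ satisfies $|\vartheta|_\infty\lesssim m^{-1/2}$. By \eqref{eq:taylor},
\[
J\big(T(\vartheta+\eps)-Q_j\vartheta\big)-Q_jS=Q_j\big(\Psi(\eps)-S\big)+Q_jA\vartheta+Q_jR(\vartheta).
\]
For $k\ge j$ we have $|Q_jx|\le|P_kx|$. As $\vartheta$ has no components below level $j$, this gives $|Q_jA\vartheta|\le\Gamma$. By \eqref{eq:proj}, the other two terms have norm $O(Mm_j^{-1/2}+M\sqrt n/m)$. So $r_j\lessapprox\rho$ by \eqref{eq:scales} and \eqref{eq:Gamma}, uniformly in $j>j_0$.

\step{Fourth step (level $j_0$)}
Write $P=P_{j_0}$, $V=V_{j_0}$ and $B=B_{j_0}$. All blocks are now of level $j_0$. An element of $\Theta_{j_0}$ has the form $\vartheta=u+w$ with $u=\lambda P\theta$ and $w=\theta-P\theta$. Here
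\[
Pw=0,\qquad|w|_\infty\lesssim m^{-1/2},\qquad|PAw|\le\Gamma .
\]
Since $\beta>1/2$, both $u$ and $\vartheta$ equal $c_I+O(D^{-1/2})$ on a block $I$, where $c_I=\lambda f(\min I/n)\in[-L,L]$.

\smallskip\noindent\emph{The weight.}
Fix $\omega\in(0,1/L]$ with $\varphi(\omega)\ne0$. Fix $0<\eta<1/(12\beta+6)$ and put $\tau=n^{-2\eta}$. Then $n^{3\eta}\log n=o(\sqrt D)$, and $D\le m$. Let $H(x)$ be the vector of all $a_{I,r}(x)$ and all
\[
b_I(x)=\frac1{|I|}\sum_{i\in I}e^{\ii\omega x_i}-\varphi(\omega).
\]
It has $O(D)$ entries, and $\Eb|H(\eps)|^2\lesssim\rho^2$ by \eqref{eq:EB} and \ref{c}. Put $\chi=\chi_0(|H|^2/\tau^2)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$ that equals one on $[0,1/2]$ and zero on $[1,\infty)$. For a unit vector $v\in V$, the derivative of each entry of $H$ at $\eps$ in direction $v$ is $O(M|v|_\infty)=O(Mm^{-1/2})$. Hence
\begin{equation}\label{eq:chi}
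\Eb[1-\chi(\eps)]\lesssim\tau^{-2}\rho^2,\qquad\Eb|P\nabla\chi(\eps)|\lesssim\tau^{-1}\sqrt{D/m}\;\Eb M\lessapprox\tau^{-1}\rho .
\end{equation}

\noindent\emph{The estimator.}
Given $y\in\R^n$, define $t_0\in V$ on each block $I$ as the constant $\omega^{-1}\arcsin s_I$, where $s_I$ is the point of $[-\sin1,\sin1]$ nearest to
\[
\operatorname{Im}\Big(\frac1{\varphi(\omega)|I|}\sum_{i\in I}e^{\ii\omega y_i}\Big).
\]
Then iterate
\[
t_{k+1}=t_k+J^{-1}P\Psi(y-t_k).
\]
With $K=\lceil\log_2n\rceil$, let $T(y)$ be the metric projection of $t_{K+1}$ onto the centered ball of radius $n$. This is a continuous map into $V$.

\smallskip\noindent\emph{The remainder.}
Let $y=\vartheta+\eps$ and $Z=\sqrt m\,|P\Psi(\eps)|_\infty$. We have $Z\lesssim\max_e|\ip e{\Psi(\eps)}|$, and $|e|_1|e|_\infty\lesssim1$ for each basis vector $e$. By Lemma~\ref{lem:moments}, the event $\{M+Z>n^\eta\}$ has probability $O(n^{-p})$ for every $p$. Since always $|T(y)-u-J^{-1}PS|\lesssim nM$, this event contributes $O(1/n)$ to \eqref{eq:rj}.

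From now on suppose that $M+Z\le n^\eta$ and $\chi(\eps)>0$. Then $|H(\eps)|\le\tau$ and $B\le2\tau$. Put $\delta_k=u-t_k\in V$ and $x_k=|\delta_k|_\infty$. The imaginary part in the definition of $t_0$ equals $\sin(\omega c_I)+O(|b_I(\eps)|+D^{-1/2})$, and $|\omega c_I|\le1$. Thus $x_0\le C_0\tau$ for a constant $C_0$. As long as $x_k\le C_0\tau$, we can apply \eqref{eq:taylor} to $y-t_k=\eps+w+\delta_k$ and get
\begin{equation}\label{eq:newton}
-J\delta_{k+1}=P\Psi(\eps)+PAw+PA\delta_k+PR(w+\delta_k).
\end{equation}
We take maximum norms. By \eqref{eq:proj} and \eqref{eq:taylor}, the first two terms are $O(n^\eta m^{-1/2})$ and the last is $O(n^\eta(m^{-1}+x_k^2))$. By \eqref{eq:proj} and \eqref{eq:compress}, the third is $O(Bx_k)$. Since $B+n^\eta x_k=O(n^{-\eta})$, we find
\[
x_{k+1}\le Cn^\eta m^{-1/2}+\tfrac12x_k\le C_0\tau .
\]
By induction this holds for all $k$, and so $x_K\lesssim n^\eta m^{-1/2}$. Also $|t_{K+1}|\lesssim\sqrt n$, so that $T(y)=t_{K+1}$. Now we take Euclidean norms in \eqref{eq:newton} with $k=K$:
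\begin{align*}
|J(T(y)-u)-PS|&\le|P(\Psi(\eps)-S)|+|PAw|+|PA\delta_K|+|R(w+\delta_K)|\\
&\lesssim n^\eta m^{-1/2}+\Gamma+n^\eta B+n^{3\eta}\sqrt n/m .
\end{align*}
By \eqref{eq:scales}, \eqref{eq:EB} and \eqref{eq:Gamma}, the last line has expectation $O(n^{3\eta}\rho)$. Together with \eqref{eq:chi} this gives $r_{j_0}\lesssim n^{4\eta}\rho$. As $\eta$ can be arbitrarily small, \eqref{eq:goal} follows. \qed

\subsection{Proof of Theorem~\ref{thm:counter}}\label{app:counter}

We construct the chain and determine its mixing rate and information. Then we exhibit a decision problem that separates the experiments.

\step{First step (the chain)}
Let $\Lambda(x)=1/(1+e^{-x})$, and put
\[
g(z)=\Lambda(z+2)-\Lambda(z+1),\qquad\nu(y)=c_\gamma(1+y^2)^{-1-\gamma/2},\qquad w(y)=1+\tfrac12\sin(2\pi Ky),
\]
where $c_\gamma$ makes $\nu$ a probability density. Let $J_\nu=\int_\R\nu'^2/\nu$ and $J_w=\int_0^1w'^2/w$. We choose the integer $K$ so large that $J_w>4J_\nu$. For a level $x_0\ge0$, to be fixed below, define
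\[
p(x,y)=\Lambda(x_0-x)\,\nu(y)+\Lambda(x-x_0)\,g(y-x)\,w(y).
\]
This is the transition density of the following move from $x$. With probability $\Lambda(x_0-x)$ the chain \emph{restarts}, which means that $y$ is drawn from $\nu$. Otherwise it \emph{descends}. In that case we draw $U\in[0,1)$ with density $w$ and, independently, $\zeta$ with distribution function $\Lambda$, and we let $y$ be the point of $U+\Z$ in $[x+\zeta-2,\,x+\zeta-1)$.

Each of $\Lambda$, $\Lambda'$, $\nu$ and $w$ is positive, and each of its derivatives is bounded in absolute value by a multiple of the function itself. This property passes to $g=\int_1^2\Lambda'(\cdot+t)\,\dd t$ and to sums and products. Hence all derivatives of $h=-\log p$ are bounded, and the stationary chain constructed next is regular.

\step{Second step (mixing and information)}
Let $s_k$ be the probability that a restart is followed by $k$ consecutive descents, with $s_0=1$. From a state $x\le k/4$, $k$ descents lead to a state below $-k/4$ unless $\zeta_1+\dots+\zeta_k>k/2$. The latter event has exponentially small probability, and so has a further descent from below $-k/4$. Since $\int_{k/4}^\infty\nu\lesssim k^{-1-\gamma}$, we get $s_k\lesssim k^{-1-\gamma}$, uniformly in $x_0$. Also $s_k\le s_1\to0$ as $x_0\to\infty$, for $k\ge1$. So the mean time $\bar s=\sum_{k\ge0}s_k$ between restarts tends to one, and we may assume $\bar s\le3/2$.

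Suppose that there is a restart at time $0$. Let $u_k$ be the probability of a restart at time $k$, and let $d_k=u_k-u_{k-1}$ with $u_{-1}=0$. The renewal equation gives
\[
\sum_{k\ge0}d_kz^k=\Big(\sum_{k\ge0}s_kz^k\Big)^{-1}=\sum_{N\ge0}\Big(-\sum_{k\ge1}s_kz^k\Big)^N .
\]
If $N$ integers sum to $k$, one of them is at least $k/N$. Thus
\[
|d_k|\lesssim\sum_{N\ge1}N(k/N)^{-1-\gamma}2^{1-N}\lesssim k^{-1-\gamma}.
\]
Let $\nu_l$ be the law of the state at time $l$, restricted to the event that the first $l$ steps are descents. It has mass $s_l$. The law at time $k$ is $\mu_k=\sum_{l\le k}u_{k-l}\nu_l$, and so
\[
\TV(\mu_k,\mu_{k-1})\le\sum_{l\le k}|d_{k-l}|s_l\lesssim k^{-1-\gamma}.
\]
Consequently $\mu_k$ converges at the rate $k^{-\gamma}$ to $\pi=\bar s^{-1}\sum_l\nu_l$, which is therefore invariant. From now on the chain is stationary with marginal law $\pi$. The probability of $k$ given consecutive steps all being descents is $\bar s^{-1}\sum_{l\ge k}s_l\lesssim k^{-\gamma}$. Distinguishing whether a restart occurs by time $k/2$, we obtain for the $k$-step kernel $p^k$
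\[
\alpha(k)\le\int\TV(p^k(x,\cdot),\pi)\,\pi(\dd x)\lesssim k^{-\gamma}.
\]

Next, $\partial\log p(\eps_0,\eps_1)$ is the conditional expectation, given $(\eps_0,\eps_1)$, of a variable that equals $(\nu'/\nu)(\eps_1)-\Lambda(\eps_0-x_0)$ after a restart and $(w'/w)(\eps_1)+\Lambda(x_0-\eps_0)$ after a descent. A descent has probability $\Eb\Lambda(\eps_0-x_0)=1-1/\bar s$, which tends to zero as $x_0\to\infty$. Jensen's inequality and \eqref{eq:Jmarkov} give $\limsup_{x_0\to\infty}J\le J_\nu$. We fix $x_0$ so large that
\begin{equation}\label{eq:gap}
J_w>2J .
\end{equation}

\step{Third step (a decision problem)}
Let $m=\lfloor n^{2\beta/(2\beta+1)}\rfloor$ and $D=\lfloor n/m\rfloor-1$. Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi^2=1$, and put
\[
f_b(t)=c\,m^{-1/2}\phi(nt/m-b),\qquad f^a=\sum_{b=1}^Da_bf_b,\qquad a\in\{-1,0,1\}^D .
\]
For a sufficiently small constant $c>0$, all $f^a$ belong to $\Fc(\beta,L)$. Let $a$ have the uniform prior. The statistician may abstain and gain zero, or name an index $b$ and gain $G(a_b)$, where
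\[
G(0)=e^{-c^2J},\qquad G(\pm1)=-\tfrac12 .
\]
Suppose that $\Delta(\Ef_{1,n},\Gf_n)\to0$ along a subsequence, to which we restrict $n$. We show that no rule in $\Gf_n$ has positive expected gain, while some rule in $\Ef_{1,n}$ has expected gain bounded away from zero. As $G$ is bounded, this contradicts $\delta(\Gf_n,\Ef_{1,n})\to0$.

\step{Fourth step (the Gaussian experiment)}
Let $v=(f_b(i/n))_{i\le n}$. Take $S$ and $\Psi$ as in the proof of Proposition~\ref{prop:markov}. On the support of $v$ we have $S_i=\Psi_i(\eps)$ and $\Eb\kappa_i(\eps)=J$, and $\Psi_i$ depends only on the coordinates $i-1,i,i+1$. Since $|v_{i+1}-v_i|\lesssim m^{-3/2}$, identity \eqref{eq:stein} gives
\[
\Eb\ip vS^2=\sum_{i,k}v_iv_k\,\Eb\,\partial_k\Psi_i(\eps)=c^2J+o(1),
\]
uniformly in $b$. By \eqref{eq:shift} and $\delta(\Ef_{1,n},\Gf_n)\to0$, the laws of $\Gf_n$ under $0$ and $f_b$ are at distance at most $c\sqrt J/2+o(1)$. This distance equals $\Pb(|\Nc(0,1)|\le\lambda_b/2)$, where $\lambda_b\in[0,\infty]$ is the Cameron-Martin norm of the shift produced by $f_b$. For $\lambda_b=c\sqrt{2J}$ this probability is $(1+O(c^2))\,c\sqrt{J/\pi}$, which exceeds $c\sqrt J/2$ if $c$ is small. For such a $c$ and large $n$ we therefore have $\lambda_b^2\le2c^2J$ for all $b$.

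Let $q_a$ be the density of the law under $f^a$ with respect to the law under $0$. Suppose that $a^-,a^0,a^+$ agree except in coordinate $b$, where they equal $-1,0,1$. The Cameron-Martin formula gives
\[
\tfrac12(q_{a^+}+q_{a^-})\ge\sqrt{q_{a^+}q_{a^-}}=e^{-\lambda_b^2/2}q_{a^0}\ge e^{-c^2J}q_{a^0}.
\]
Hence $\sum_aG(a_b)q_a\le0$ for every $b$ and almost every observation. No rule in $\Gf_n$ has positive expected gain.

\step{Fifth step (the regression experiment)}
The following holds with probability tending to one, uniformly over starting points $x\ge5m$:
\begin{equation}\label{eq:excursion}
\text{the next $m$ steps are descents, and the chain stays at or above }x-3m .
\end{equation}
Indeed, by Kolmogorov's inequality the first $m$ partial sums of the $\zeta_i$ exceed $-m$ with probability tending to one, and a restart from a state $\ge2m$ has probability at most $e^{x_0-2m}$.

Let $b^*$ be the first $b\in\{1,\dots,D\}$ with $Y_{bm,n}\ge5m$, if there is one. Since $f^a(bm/n)=0$, it is a function of the errors alone, and $b^*m$ is a stopping time. By the law of large numbers there are at least $n/(4\bar s)$ restarts in $\{1,\dots,\lfloor n/2\rfloor\}$, with probability tending to one. The values at successive restarts are independent with density $\nu$, and each exceeds $10m$ with probability $\asymp m^{-1-\gamma}$. Moreover,
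\[
nm^{-1-\gamma}\ge n^{(1-2\beta\gamma)/(2\beta+1)}\ge1 .
\]
So with probability bounded away from zero the chain exceeds $10m$ by time $n/2$. By \eqref{eq:excursion}, $\liminf_n\Pb(b^*\text{ exists})>0$.

Put $\psi=-w'/w$ and
\[
Z=(mJ_w)^{-1/2}\sum_{i=1}^m\phi(i/m)\,\psi(Y_{b^*m+i,n}).
\]
Our rule names $b^*$ if it exists and $|Z|\le d$, and abstains otherwise. Condition on $b^*=b$. Since $\psi$ has period one, \eqref{eq:excursion} shows that with probability tending to one
\[
\psi(Y_{bm+i,n})=\psi\big(U_i+a_bcm^{-1/2}\phi(i/m)\big),\qquad i=1,\dots,m,
\]
where the $U_i$ are independent with density $w$. We have $\int_0^1\psi w=0$ and $\int_0^1\psi^2w=\int_0^1\psi'w=J_w$. A Taylor expansion and the central limit theorem show that $Z$ converges in law to $\Nc(a_bc\sqrt{J_w},1)$, uniformly in $a$ and $b$. The conditional expected gain thus tends to
\[
\tfrac13\Big(e^{-c^2J}\,\Pb\big(|\Nc(0,1)|\le d\big)-\Pb\big(|\Nc(c\sqrt{J_w},1)|\le d\big)\Big).
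\]
As $d\to0$, the ratio of the second probability to the first tends to $e^{-c^2J_w/2}$. By \eqref{eq:gap} the limit of the gain is positive for a small fixed $d$. This is the required contradiction. The last assertion of the theorem now follows from Corollary~\ref{cor}. \qed

\section{Proofs for Section~\ref{s:score}}\label{app:examples}

We use Davydov's inequality \cite{Dav68}. It states that $|\Cov(X,X')|\le C\alpha^{1-2/p}\|X\|_p\|X'\|_p$ for $p>2$, where $\alpha$ is the strong mixing coefficient between $X$ and $X'$ and $C$ is universal.

\subsection{Proof of Proposition~\ref{prop:markov}}

Write $h_t(x)=h(x_{t-r},\dots,x_t)$. Given $\eps_{1-r},\dots,\eps_0$, the vector $(\eps_1,\dots,\eps_{n+r})$ has density $\exp(-\sum_{t=1}^{n+r}h_t)$. Integration by parts shows that $S_i=\sum_{t=i}^{i+r}\partial_ih_t$, evaluated along the chain, defines a score of $(\eps_1,\dots,\eps_n)$. Define $\Psi_i$ by the same sum for $r<i\le n-r$, and put $\Psi_i=0$ otherwise. Condition \ref{a} follows from regularity and stationarity, on bounding the $p$th power of the maximum by the sum of the $p$th powers.

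For $r<i\le n-r$, the variable $\kappa_i(\eps)$ is a fixed function of $\eps_{i-r},\dots,\eps_{i+r}$. It has moments of all orders and mean $\Eb\,\partial^2h$. By Davydov's inequality, the autocovariances of $\kappa_i(\eps)$ and of $e^{\ii\omega\eps_i}$ at lag $k$ are $O(k^{-\gamma'})$. This gives \ref{b} with $J=\Eb\,\partial^2h$, and it gives \ref{c}.

It remains to prove \eqref{eq:Jmarkov}. Write the argument of $h$ as $(x,y)\in\R^r\times\R$. The $r$-step transition density is positive and continuous. So the invariant law on $\R^r$ is unique, and its density is bounded below on compact sets. By regularity, $\partial^2e^{-h}=((\partial h)^2-\partial^2h)e^{-h}$ is then integrable over $C\times\R$ for compact $C$. For $g\in C_c^\infty(\R^r)$, integration by parts with a cutoff in $y$ gives
\[
\iint g(x)\,\partial^2e^{-h(x,y)}\,\dd y\,\dd x=\iint\partial^2g(x)\,e^{-h(x,y)}\,\dd y\,\dd x=\int\partial^2g(x)\,\dd x=0 .
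\]
Thus $\int\partial^2e^{-h(x,y)}\,\dd y=0$ for almost all $x$, and $\Eb\,\partial^2h=\Eb(\partial h)^2$. If this number were zero, $h$ would not change when a constant is added to all its arguments. All diagonal translates of the invariant law would then be invariant, contrary to uniqueness. \qed

\subsection{Proof of Proposition~\ref{prop:other}}

Below, $\varrho\in(0,1)$ is a constant that may change from line to line.

\step{A common reduction}
Let $(Z_i)_{i\in\Z}$ be stationary and geometrically strongly mixing. Call an $L^2$-bounded array $(F_{i,n})$ \emph{local} if there are functions $G_k$, $k\ge0$, with $\sup_k\|G_k(Z_{-k},\dots,Z_k)\|_4<\infty$ and
\[
\|F_{i,n}-G_k(Z_{i-k},\dots,Z_{i+k})\|_2\lesssim\varrho^k\qquad\text{whenever }k<i\le n-k .
\]
In that case $G_k(Z_{i-k},\dots,Z_{i+k})$ converges geometrically in $L^2$ to a stationary sequence $F_i$, and $\sum_i\|F_{i,n}-F_i\|_2=O(1)$. By Davydov's inequality, $(F_i)$ has summable autocovariances.

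Suppose that \ref{a} holds, that $\eps_i$ converges in law, and that $\kappa_i(\eps)$ and $e^{\ii\omega\eps_i}$ are local. Then \ref{b} and \ref{c} hold with $\gamma=1$ and some $J\in\R$, and \eqref{eq:J} follows. To see that $J>0$, choose $\omega\ne0$ with $\varphi(\omega)\ne0$. By \eqref{eq:stein},
\[
\Eb\Big[\sum_iS_i\sum_k(e^{\ii\omega\eps_k}-\varphi(\omega))\Big]=\ii\omega\varphi(\omega)\,n+o(n).
\]
The Cauchy-Schwarz inequality gives $JC_\omega\ge\omega^2|\varphi(\omega)|^2>0$.

\step{Hidden Markov errors}
Take $Z_i=\eps_i$, which inherits geometric mixing from $(X_i)$. Locality of $e^{\ii\omega\eps_i}$ is trivial. Let $\Psi$ be the negative logarithmic gradient of the density of $\eps$, and let $S=\Psi(\eps)$. If $\Eb_y$ denotes expectation over the hidden chain given $\eps=y$, then
\[
\Psi_i(y)=\Eb_y\,g'_{X_i}(y_i),\qquad\partial_k\Eb_yF=\Eb_y\partial_kF-\Cov_y\big(F,g'_{X_k}(y_k)\big).
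\]
So the first and second derivatives of $\Psi_i$ are sums of joint cumulants, of order at most three, of the variables $g',g'',g'''$ at the sites involved.

Given $\eps=y$, the hidden chain is an inhomogeneous Markov chain in both time directions. Its transition probabilities have the form $\Pi(x,x')c(x')/\sum_{x''}\Pi(x,x'')c(x'')$, where $c\ge0$ and $\Pi$ is the forward or backward transition matrix of $(X_i)$. They are at least $(\min\Pi/\max\Pi)\,c(x')/\sum_{x''}c(x'')$. The conditional chain therefore forgets its state at a geometric rate that does not depend on $y$, also if a terminal state is fixed (compare \cite[Section~4.3]{CMR05}). Each of the above cumulants is thus at most $\varrho^d$ times a polynomial in the $|y_i|$ involved, where $d$ is the diameter of the set of sites. This proves \ref{a}.

Let $G_k$ be the function $\kappa_{k+1}$ for the sample size $2k+1$. We compare it with
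\[
\kappa_i(y)=\Eb_y\,g''_{X_i}(y_i)-\sum_l\Cov_y\big(g'_{X_i}(y_i),g'_{X_l}(y_l)\big).
\]
In both, the terms with $|l-i|>k/2$ contribute $O(\varrho^k)$ in $L^2$. Consider the laws of $(X_l)_{|l-i|\le k/2}$ given all observations and given only those in $[i-k,i+k]$. Both are mixtures of the same laws, obtained by fixing $X_{i-k}$ and $X_{i+k}$ in addition. By forgetting in both directions, they are at distance $O(\varrho^k)$. So the remaining terms differ by $O(\varrho^k)$ in $L^2$, and $\kappa_i(\eps)$ is local.

\step{GARCH errors}
Let $\tilde v_t(x)$ be the solution of the variance recursion with data $x$ and initial value $a_0$. Put
\[
h_t=\tfrac12\log\tilde v_t+\frac{x_t^2}{2\tilde v_t},\qquad\Psi=\nabla\sum_{t\le n}h_t .
\]
The same formula with the true initial value $v_1$ gives a score $S$. For $l<t$ we have $\tilde v_t\ge a_0+a_1b^{t-1-l}x_l^2$. Hence
\begin{equation}\label{eq:ratios}
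|\partial_l\tilde v_t|/\tilde v_t\lesssim b^{(t-l)/2},\qquad\partial_l^2\tilde v_t/\tilde v_t\lesssim b^{t-l},
\end{equation}
and all other derivatives of $\tilde v_t$ vanish. A derivative of $h_t$ with respect to one to three coordinates $l_1,l_2,\ldots\le t$ is a polynomial in $x_t\tilde v_t^{-1/2}$, $\tilde v_t^{-1/2}$ and the ratios in \eqref{eq:ratios}. It is bounded by a multiple of $(1+x_t^2/\tilde v_t)\prod_sb^{(t-l_s)/2}$.

We have $v_t-\tilde v_t(\eps)=O(b^t)$. Moreover, $\tilde v_t^{1/2}\ge a_0^{1/2}$ is Lipschitz for the maximum norm, uniformly in $t$. So $x_t^2/\tilde v_t\lesssim1+Z_t^2$ at $x=\eps+u$ for $|u|_\infty\le1$, and $|S-\Psi(\eps)|_1\lesssim\sum_tb^t(1+Z_t^2)$. This proves \ref{a}.

For locality we use the innovations $(Z_i)$. Let $(\eps_t',v_t')$ be the process started at time $i-k$ with variance $a_0$ and driven by the same innovations. Since $\sup_t\Eb v_t<\infty$,
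\[
\Eb|\eps_t-\eps_t'|\lesssim\Eb|v_t-v_t'|\lesssim(a_1+b)^{t-i+k}.
\]
Hence $e^{\ii\omega\eps_i}$ is local, and by the same contraction $\eps_i$ converges in law. For $\kappa_i=\sum_{t,l}\partial_i\partial_lh_t$, let $G_k$ be the corresponding quantity computed from the sample $\eps'_{i-k},\dots,\eps'_{i+k}$. In both, the terms with $|t-i|>k/2$ or $|l-i|>k/2$ contribute $O(\varrho^k)$ in $L^2$. In the remaining terms, the first argument of the polynomials is $Z_t(1+O(b^t))$ in one case and $Z_t$ in the other. The other arguments are bounded and differ by $O(\varrho^k)$ in $L^1$, hence also in $L^4$. So $\kappa_i(\eps)$ is local. The functions $G_k$, and therefore $J$, do not depend on the law of $v_1$. \qed

\begin{thebibliography}{DKPR87}

\bibitem[BCLZ04]{BCLZ04} Brown, L.~D., Carter, A.~V., Low, M.~G. and Zhang, C.-H. Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. \emph{Ann. Statist.} 32 (2004), 2074--2097.

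\bibitem[BL96]{BL96} Brown, L.~D. and Low, M.~G. Asymptotic equivalence of nonparametric regression and white noise. \emph{Ann. Statist.} 24 (1996), 2384--2398.

\bibitem[BZ98]{BZ98} Brown, L.~D. and Zhang, C.-H. Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. \emph{Ann. Statist.} 26 (1998), 279--287.

\bibitem[Car09]{Car09} Carter, A.~V. Asymptotically sufficient statistics in nonparametric regression experiments with correlated noise. \emph{J. Probab. Stat.} (2009), Article ID 275308.

\bibitem[CMR05]{CMR05} Capp\'e, O., Moulines, E. and Ryd\'en, T. \emph{Inference in Hidden Markov Models}. Springer, New York, 2005.

\bibitem[Dav68]{Dav68} Davydov, Yu.~A. Convergence of distributions generated by stationary stochastic processes. \emph{Theory Probab. Appl.} 13 (1968), 691--696.

\bibitem[Dav73]{Dav73} Davydov, Yu.~A. Mixing conditions for Markov chains. \emph{Theory Probab. Appl.} 18 (1973), 312--328.

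\bibitem[DK21]{DK21} Dette, H. and Kroll, M. Asymptotic equivalence for nonparametric regression with dependent errors: Gauss-Markov processes. arXiv:2104.09485, 2021.

\bibitem[DKPR87]{DKPR87} Duane, S., Kennedy, A.~D., Pendleton, B.~J. and Roweth, D. Hybrid Monte Carlo. \emph{Phys. Lett. B} 195 (1987), 216--222.

\bibitem[GN98]{GN98} Grama, I. and Nussbaum, M. Asymptotic equivalence for nonparametric generalized linear models. \emph{Probab. Theory Related Fields} 111 (1998), 167--214.

\bibitem[GN02]{GN02} Grama, I. and Nussbaum, M. Asymptotic equivalence for nonparametric regression. \emph{Math. Methods Statist.} 11 (2002), 1--36. arXiv:2412.14800.

\bibitem[GN06]{GN06} Grama, I.~G. and Neumann, M.~H. Asymptotic equivalence of nonparametric autoregression and nonparametric regression. \emph{Ann. Statist.} 34 (2006), 1701--1732.

\bibitem[GNZ10]{GNZ10} Golubev, G.~K., Nussbaum, M. and Zhou, H.~H. Asymptotic equivalence of spectral density estimation and Gaussian white noise. \emph{Ann. Statist.} 38 (2010), 181--214.

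\bibitem[JMR26]{JMR26} Jirak, M., Meister, A. and Rohde, A. Asymptotic equivalence for nonparametric additive regression. arXiv:2602.10274, 2026.

\bibitem[LY00]{LY00} Le Cam, L. and Yang, G.~L. \emph{Asymptotics in Statistics: Some Basic Concepts}. 2nd ed., Springer, New York, 2000.

\bibitem[MT09]{MT09} Meyn, S. and Tweedie, R.~L. \emph{Markov Chains and Stochastic Stability}. 2nd ed., Cambridge University Press, Cambridge, 2009.

\bibitem[Pis86]{Pis86} Pisier, G. Probabilistic methods in the geometry of Banach spaces. In: \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, Berlin, 1986, 167--241.

\bibitem[Rei08]{Rei08} Rei\ss, M. Asymptotic equivalence for nonparametric regression with multivariate and random design. \emph{Ann. Statist.} 36 (2008), 1957--1982.

\bibitem[Sch14]{SH14} Schmidt-Hieber, J. Asymptotic equivalence for regression under fractional noise. \emph{Ann. Statist.} 42 (2014), 2557--2585.

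\bibitem[Swe85]{Swe85} Swensen, A.~R. The asymptotic distribution of the likelihood ratio for autoregressive time series with a regression trend. \emph{J. Multivariate Anal.} 16 (1985), 54--70.

\end{thebibliography}

\end{document}
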